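\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide,enumitem,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Th}{\mathcal{T}_h}
\newcommand{\mean}[2]{\left\langle #1\right\rangle_{#2}}
\newcommand{\dist}{\operatorname{dist}}

\title[A proximal Galerkin method for Bellman equations]{A proximal Galerkin method of arbitrary order\\ for degenerate Bellman equations}
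\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the logarithmic proximal Galerkin (LPG) method, a finite element method of arbitrary degree $p\ge2$ for second-order Bellman equations with anisotropic and possibly degenerate diffusion. Its discrete equations have the usual finite element sparsity. The analysis requires neither monotonicity, nor uniform ellipticity, nor a Cordes condition. We prove that the discrete equations are solvable and that each of their solutions approximates a $C^{0,\gamma}$ viscosity solution in the maximum norm with error $O(h^{\gamma(p-1)/(p+1)}|\ln h|)$. For Lipschitz solutions, the exponent exceeds the classical value $1/2$ once $p\ge4$, and it tends to one as $p$ grows. A sequence of $O(|\ln h|)$ such solves satisfies a best approximation estimate in the maximum norm and attains order $p-1$ for smooth solutions, both up to logarithmic factors. The results cover periodic problems and bounded Lipschitz domains, including the degenerate Monge--Amp\`ere equation.

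\medskip
\noindent\textit{Key words}. Hamilton--Jacobi--Bellman equations, viscosity solutions, non-monotone schemes, latent variables, maximum norm error estimates

\smallskip
\noindent\textit{MSC codes}. 35J70, 49L25, 65N15, 65N30.
\end{abstract}

\maketitle

\section{Introduction}
This paper develops the logarithmic proximal Galerkin (LPG) method for the Bellman equation
\begin{equation}\label{eq:bellman}
F[u]:=\sup_{a\in\cA}\,(L^au-f^a)=0,\qquad
L^av:=-A^a:D^2v+b^a\cdot\nabla v+c^av,\qquad A^a:=\sigma^a(\sigma^a)^{\top}.
\end{equation}
The method is stated in Algorithms~\ref{alg:step} and~\ref{alg:iter}. It has (i) the fixed stencil of a standard finite element method, (ii) arbitrarily high order for smooth solutions, and (iii) uniform convergence, with a rate, to nonsmooth viscosity solutions, however degenerate the matrices $A^a$ may be. Reconciling these properties is a long-standing problem in the numerical analysis of fully nonlinear equations; see the surveys \cite{FGN,NSZ} and the recent discussion in \cite{BCDN}. We know of no earlier discretization that has all three.

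We build on the work of Fu, Keith, and Masri \cite{FKM}, which extends the proximal Galerkin method of Keith and Surowiec \cite{KS}. They use the maximum principle to recast anisotropic diffusion as a problem with pointwise constraints. A Bregman proximal step then expresses the constrained unknown as a monotone function of a latent variable, so that its bounds hold at every point and for every polynomial degree. Their subjects are linear diffusion and obstacle problems. Here, we apply the same device to the occupation measure of the control problem behind \eqref{eq:bellman}. Pointwise positivity of this measure takes over the role usually played by monotonicity of the scheme.

\subsection{Monotone schemes}
Stable, consistent, and monotone schemes converge to the viscosity solution \cite{BS}. Monotonicity has two well-known costs. The consistency order is at most two \cite{Oberman}, and no fixed stencil can accommodate all positive semidefinite diffusion matrices \cite{MW,Kocan}. Accordingly, convergent methods either restrict the diffusion and the mesh \cite{JS} or use stencils that widen under refinement \cite{DJ,FJ}. Filtered schemes \cite{FO} can improve the accuracy in smooth regions, but they contain a monotone scheme and inherit its stencil.

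Error estimates for degenerate equations go back to Krylov's method of shaking the coefficients \cite{Krylov00}. For Lipschitz solutions, the rate $h^{1/2}$ is proved in \cite{Krylov05,DK} when the diffusion decomposes along a fixed set of grid directions. General monotone schemes are treated, with smaller exponents, in \cite{BJ02,BJ07}. Under uniform ellipticity and further smoothness assumptions, the rate $h^{2/3}$ is obtained in \cite{Krylov14}.

\medskip
\paragraph{\bf Distinguishing properties:}
LPG places no condition on the directions or the rank of the diffusion. For Lipschitz solutions, it converges in the maximum norm with order $(p-1)/(p+1)$, up to one logarithm. Thus, every order below one is reached with a stencil that does not depend on $h$.

\subsection{Non-monotone and optimization-based methods}
High-order Galerkin methods are well understood for strong solutions under the Cordes condition \cite{SS,BCDN}, which implies uniform ellipticity. Residual minimization based on the Alexandrov--Bakelman--Pucci estimate converges uniformly for a class of operators that admit such an estimate \cite{GT}. Convergence results for non-monotone schemes are also given in \cite{FL}, for a low-order narrow-stencil method, and in \cite{BC}, by means of local comparison.

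The closest approach to ours is linear programming. The solution of \eqref{eq:bellman} is the supremum of its smooth subsolutions \cite{FV}, so one may maximize the integral of a subsolution over a linear trial space \cite{dFVR,HVR,KHJ}. The resulting error bounds are in (weighted) $L^1$ norms, since the objective does not detect a large error on a small set.

\medskip
\paragraph{\bf Distinguishing properties:}
In LPG, the trial functions are scaled logarithms of finite element functions. The exponential of a discrete error is then an admissible test function. This yields exponential integrability of the error, and the passage to the maximum norm costs only a logarithm.

\subsection{Main contributions and outline}
\begin{itemize}[leftmargin=*]
\item Section~\ref{sec:model} states the model problems and two lemmas on subsolutions, which are proved in Appendix~\ref{sec:appendix}.
\item Section~\ref{sec:lvpp} derives the proximal step and introduces the logarithmic superposition operator.
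\item Section~\ref{sec:disc} defines the method and proves solvability (Theorem~\ref{thm:exist}) and stability (Lemma~\ref{lem:stab}).
\item Section~\ref{sec:error} contains the first main result, Theorem~\ref{thm:holder}, which gives the maximum norm rate of a single solve for H\"older continuous solutions. A convex variant with a unique solution and guaranteed lower bounds is given in Proposition~\ref{prop:convex}.
\item Section~\ref{sec:iter} contains the second main result, Theorem~\ref{thm:iter}. It is a best approximation estimate for an iteration that needs no knowledge of the regularity of the solution. High-order rates follow in Corollary~\ref{cor:rates}.
\end{itemize}
The results concern the discretization error as $h\to0$. All integrals are assumed to be exact. We do not analyze quadrature or the cost of the nonlinear solves, and we report no computations. Convexity of $F$ is essential, so Isaacs equations are not covered.

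\subsection{Notation}
The set $\Omega$ is either the torus $\R^d/\mathbb Z^d$ or a bounded connected Lipschitz domain in $\R^d$, $d\ge1$. On the torus, all functions are periodic, all boundary terms and boundary conditions are omitted, and $\dist(x,\partial\Omega)=\infty$. We write $\mean{v}{D}$ for the mean value of $v$ over $D$, taken with respect to surface measure if $D=\partial\Omega$. We also set
\[
\|v\|_\infty=\|v\|_{L^\infty(\Omega)},\qquad |v|_j=\|D^jv\|_{L^\infty(\R^d)},\qquad \Lambda=\ln(1/h),
\]
where $h$ is the mesh size. The notation $X\lesssim Y$ means $X\le CY$. Constants $C$, and the threshold in the phrase ``for small $h$'', may depend on the quantities fixed in Section~\ref{sec:model}, on the constants in Conditions~\ref{cond:measure} and~\ref{cond:space}, and on the number $\beta$ in \eqref{eq:beta}. Unless indicated, they do not depend on $h$, on the iteration index, or on the parameters $\kappa$ and $\phi$ introduced below.

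\section{Model problems}\label{sec:model}
Let $\cA$ be any nonempty set and let $0<\gamma\le1$. We assume that $\sigma^a$, $b^a$, and $c^a\ge0$ are bounded and Lipschitz on $\overline\Omega$, and that $f^a$ is bounded in $C^{0,\gamma}(\overline\Omega)$, all uniformly in $a\in\cA$. The matrices $\sigma^a(x)$ have $d$ rows and a fixed number of columns, and they may vanish.

\begin{problem}[Periodic problem]\label{pb:periodic}
Let $\Omega$ be the torus and assume that $c^a\ge\lambda$ for a constant $\lambda>0$. Find a viscosity solution $u\in C^{0,\gamma}(\Omega)$ of \eqref{eq:bellman}. In this case, we set $B\equiv\max(1,1/\lambda)$.
\end{problem}

\begin{problem}[Boundary value problem]\label{pb:bvp}
Let $\Omega$ be a bounded Lipschitz domain and $g\in C^{0,\gamma}(\partial\Omega)$. Assume that some $B\in C_c^\infty(\R^d)$ satisfies
\begin{equation}\label{eq:barrier}
B\ge1\quad\text{and}\quad L^aB\ge1\quad\text{in }\overline\Omega,\qquad\forall a\in\cA.
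\end{equation}
Find $u\in C^{0,\gamma}(\overline\Omega)$ with the following two properties.
\begin{enumerate}[label=(\alph*)]
\item The function $u$ is a viscosity subsolution of \eqref{eq:bellman} in $\Omega$, and $u\le g$ on $\partial\Omega$.
\item If $y\in C^2(\overline\Omega)$ touches $u$ from below at $x\in\overline\Omega$, then either $F[y](x)\ge0$, or $x\in\partial\Omega$ and $u(x)=g(x)$.
\end{enumerate}
\end{problem}

Throughout, $u$ denotes a solution of one of these problems. Note that \eqref{eq:barrier} holds in both. Problem~\ref{pb:periodic} always has a solution, possibly after decreasing $\gamma$, and one may take $\gamma=1$ if the $f^a$ are uniformly Lipschitz and $\lambda$ is large; see \cite{CIL,BJ02}. Problem~\ref{pb:bvp} includes every H\"older continuous viscosity solution that attains the Dirichlet data $g$. For large $g$, it becomes the state constraint problem.

\begin{example}[Monge--Amp\`ere equation]
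Let $\Omega$ be convex and contained in the ball $\{|x|\le r\}$, and let $f_0\ge0$. A convex viscosity solution of $\det D^2u=f_0^d$ solves \eqref{eq:bellman} with
\[
\cA=\{A=A^\top\succeq0:\operatorname{tr}A=1\},\qquad L^Av=-A:D^2v,\qquad f^A=-d(\det A)^{1/d}f_0;
\]
see \cite{FJ}. Condition \eqref{eq:barrier} holds with $B=1+(r^2-|x|^2)/2$ near $\overline\Omega$. Our results therefore apply whenever $f_0$ and $u$ are H\"older continuous on $\overline\Omega$, even if $f_0$ vanishes on an open set.
\end{example}

We call $v\in W^{2,\infty}(\Omega)$ a \emph{strong subsolution} if $L^av\le f^a$ a.e.\ in $\Omega$ for every $a\in\cA$ and $v\le g$ on $\partial\Omega$. The set of strong subsolutions that belong to $C^\infty(\R^d)$ is denoted by $\cK$. The theory of viscosity solutions enters our analysis only through the next two lemmas.

\begin{lemma}[Comparison]\label{lem:comp}
Let $\theta>0$ be sufficiently small, $\rho\ge0$, and $y\in W^{2,\infty}(\Omega)$. Assume that $y\le g+\rho$ on $\partial\Omega$ and that, for every $a\in\cA$, we have $L^ay-f^a\le\rho$ at almost every $x\in\Omega$ with $\dist(x,\partial\Omega)>\theta$. Then
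\[
y-u\le\big(\rho+C\theta^\gamma(1+\|y\|_{W^{2,\infty}(\Omega)})\big)\|B\|_\infty\quad\text{in }\overline\Omega.
\]
In particular, every strong subsolution lies below $u$.
\end{lemma}

\begin{lemma}[Smooth subsolutions]\label{lem:smooth}
For every sufficiently small $t>0$, there exists $v_t\in\cK$ such that $\|u-v_t\|_\infty\le Ct^\gamma$ and $|v_t|_j\le C_jt^{\gamma-j}$ for all $j\ge1$.
\end{lemma}

In the absence of a boundary, Lemma~\ref{lem:smooth} is Krylov's regularization \cite{Krylov00,BJ02}. We include a proof because we need it on Lipschitz domains.

\section{The latent variable proximal step}\label{sec:lvpp}
This section motivates the method. The later proofs use only Condition~\ref{cond:measure}, definition \eqref{eq:U}, and inequality \eqref{eq:chain} from it.

\subsection{A bound-constrained dual problem}
We first fix a reference measure on the controls. Write $Q^a=(A^a,b^a,c^a,f^a)$.

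\begin{condition}\label{cond:measure}
The set $\cA$ carries a probability measure $\mu$ for which $Q^a(x)$ is measurable in $a$. There are constants $c_\mu>0$ and $n\ge0$ such that
\[
\mu\{a:|Q^a(x)-Q^{a_0}(x)|\le\theta\}\ge c_\mu\theta^n\qquad\forall x\in\overline\Omega,\ a_0\in\cA,\ 0<\theta\le1.
\]
\end{condition}

\begin{remark}[Validity of Condition~\ref{cond:measure}]
Such a measure always exists. For finite $\cA$, take the uniform measure. In general, the points $(x,Q^a(x))$ form a bounded subset of some $\R^D$. Choose a $2^{-k}$-net in this subset with at most $C2^{kD}$ points, and let $\mu_k$ be the uniform measure on the controls that occur in the net. For any $(x,a_0)$, one of these controls satisfies $|Q^a(x)-Q^{a_0}(x)|\le C2^{-k\gamma}$. Hence, $\mu=\sum_{k\ge1}2^{-k}\mu_k$ satisfies the condition with $n=(D+1)/\gamma$.
\end{remark}

Means over $\Omega\times\cA$ are taken with respect to $\mathrm dx\otimes\mu$. By Lemmas~\ref{lem:comp} and~\ref{lem:smooth}, $\mean{u}{\Omega}=\sup_{v\in\cK}\mean{v}{\Omega}$. The formal dual of this linear program is to minimize $\mean{f^am^a}{\Omega\times\cA}+\mean{g\,m^\partial}{\partial\Omega}$ subject to the Fokker--Planck equation
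\begin{equation}\label{eq:FP}
\mean{m^aL^az}{\Omega\times\cA}+\mean{m^\partial z}{\partial\Omega}=\mean{z}{\Omega}\qquad\forall z\in W^{2,\infty}(\Omega)
\end{equation}
and to the pointwise bounds $m^a\ge0$ and $m^\partial\ge0$. The pair $m=(m^a,m^\partial)$ represents the occupation and exit measures of the controlled diffusion \cite{FV}.

\subsection{The latent variable}
As in \cite{KS,FKM}, we treat the bounds by a proximal step with the Shannon entropy. We add to the dual objective $\alpha^{-1}$ times the Kullback--Leibler divergence of $m$ from the constant density $1$, and we introduce the latent variable $\psi=\ln m$. If $u_\alpha$ denotes the multiplier of \eqref{eq:FP}, the optimality conditions are \eqref{eq:FP} and
\begin{equation}\label{eq:latent}
m=\exp\psi,\qquad \psi^a=\alpha(L^au_\alpha-f^a),\qquad\psi^\partial=\alpha(u_\alpha-g).
\end{equation}
This is one step of the exponential method of multipliers \cite{TB}. A related pair of equations appears in Evans' approach to weak KAM theory \cite{Evans}.

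\subsection{A second superposition operator}
Let $z\in W^{2,\infty}(\Omega)$ have a positive infimum. The chain rule and the bound $z(1-\ln z)\le1$ give
\begin{equation}\label{eq:chain}
L^az=zL^a(\ln z)-z\,|(\sigma^a)^\top\nabla\ln z|^2+c^az(1-\ln z)\le zL^a(\ln z)+c^a .
\end{equation}
Since $m>0$, this inequality may be inserted into \eqref{eq:FP}. The choice $z=\exp((v-u_\alpha)/\kappa)$, with $v$ a subsolution and $\kappa>0$ small, then bounds an exponential moment of $v-u_\alpha$.

A space of piecewise polynomials does not contain this test function. We therefore represent $u_\alpha$ through a latent variable as well. Given $\kappa>0$ and a reference function $\phi\in C^\infty(\R^d)$, define
\begin{equation}\label{eq:U}
\cU(w)=\phi+\kappa\ln w,\qquad w>0.
\end{equation}
If $w$ ranges over the positive elements of a linear space $V_h$, the natural test functions at $\cU(w)$ are the quotients $\varphi/w$ with $\varphi\in V_h$. They include
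\[
\exp\big((\cU(w^*)-\cU(w))/\kappa\big)=w^*/w
\]
for every positive $w^*\in V_h$. The exponential test is thus available at the discrete level, with no projection error.

Logarithmic transformations are classical in stochastic control \cite{FS}, and their limit as $\kappa\to0$ underlies max-plus methods for first-order equations \cite{AGL}. In our setting, \eqref{eq:U} does not linearize the equation. Its purpose is to supply the test function above.

\section{Spatial discretization}\label{sec:disc}
\subsection{Finite element spaces}
Consider a shape regular, quasi-uniform background mesh of simplices or boxes that covers $\overline\Omega$. It need not fit the boundary. Let $\Th$ consist of the closed elements whose interiors meet $\Omega$, and let $\Omega_h\supset\overline\Omega$ be their union. Fix an integer $p\ge2$.

\begin{condition}\label{cond:space}
The space $V_h$ is the restriction to $\Omega_h$ of a space of $C^1$ piecewise polynomials of bounded degree. There is a map $I_h:C^\infty(\R^d)\to V_h$ such that
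\[
\|D^j(v-I_hv)\|_{L^\infty(T)}\lesssim h^{p+1-j}\|D^{p+1}v\|_{L^\infty(T^*)},\qquad j=0,1,2,\quad T\in\Th,
\]
where $T^*$ is the set of points within a fixed multiple of $h$ from $T$.
\end{condition}

Tensor-product splines of degree $p$ satisfy this condition in every dimension \cite{Schumaker}. On unstructured triangulations, so do the Hsieh--Clough--Tocher element ($p=3$, with $\Th$ the split mesh) and the Argyris element ($p=5$) \cite{Ciarlet}. We set
\begin{equation}\label{eq:eps}
\epsilon=h^{(p-1)/(p+1)},\qquad\text{so that}\qquad(h/\epsilon)^{p+1}=h^2 .
\end{equation}
For small $h$, the set $\Omega^*=\{x:\dist(x,\Omega)\le\epsilon\}$ contains every $T^*$.

The latent variable $w_h$ is sought in the open cone
\[
W_h=\{w\in V_h:\ w>\tfrac14\mean{w}{T}\text{ on }T,\ \ \forall T\in\Th\}.
\]
Averaging the defining inequality shows that $\mean{w}{T}>0$, so the elements of $W_h$ are positive. By inverse estimates, $\|D^jw\|_{L^\infty(T)}\lesssim h^{-j}\mean{w}{T}$. Therefore,
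\begin{equation}\label{eq:inverse}
\max_Tw\lesssim\min_Tw,\qquad\|D^j\ln w\|_{L^\infty(T)}\lesssim h^{-j},\qquad j=1,2,3,\quad w\in W_h.
\end{equation}
To keep $w_h$ inside this cone, we use the local stabilization term
\[
\cS(w)=\sum_{T\in\Th}\int_T\Theta\Big(\frac{w}{\mean{w}{T}}\Big)\,\mathrm dx,\qquad
\Theta(s)=\Big(\frac{\max(2-4s,0)}{4s-1}\Big)^{d+1},\quad s>\tfrac14 .
\]
The function $\Theta$ is $C^1$, nonincreasing, and zero for $s\ge1/2$. The derivative of $\cS$ is
\begin{equation}\label{eq:Sprime}
\cS'(w)\varphi=\sum_{T\in\Th}\int_T\Theta'\Big(\frac{w}{\mean{w}{T}}\Big)\frac{\varphi\mean{w}{T}-w\mean{\varphi}{T}}{\mean{w}{T}^2}\,\mathrm dx .
\end{equation}

\subsection{The logarithmic proximal Galerkin method}
Fix a number
\begin{equation}\label{eq:beta}
\beta\ge4\|B\|_\infty\ge4 .
\end{equation}
Algorithm~\ref{alg:step} is the Galerkin discretization of \eqref{eq:FP}--\eqref{eq:latent} with the trial functions \eqref{eq:U} and the step size $\alpha=\beta/\kappa$.

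\begin{algorithm}[htb]
\caption{The Logarithmic Proximal Galerkin Step}\label{alg:step}
\begin{algorithmic}[1]
\State \textbf{input:} A number $\kappa>0$ and a function $\phi\in C^\infty(\R^d)$, which define $\cU$ by \eqref{eq:U}.
\State Find $w_h\in W_h$ such that, for all $\varphi\in V_h$,
\begin{equation}\label{eq:scheme}
\mean{e^{\psi_h^a}L^a\Big(\frac{\varphi}{w_h}\Big)}{\Omega\times\cA}
+\mean{e^{\psi_h^\partial}\frac{\varphi}{w_h}}{\partial\Omega}
+\cS'(w_h)\varphi=\mean{\frac{\varphi}{w_h}}{\Omega},
\end{equation}
where $\psi_h^a=(\beta/\kappa)(L^a\cU(w_h)-f^a)$ and $\psi_h^\partial=(\beta/\kappa)(\cU(w_h)-g)$.
\State \textbf{output:} $u_h=\cU(w_h)$.
\end{algorithmic}
\end{algorithm}

\begin{remark}[Stencil]
System \eqref{eq:scheme} has $\dim V_h=O(h^{-d})$ equations and unknowns. The equation for a basis function $\varphi$ involves $w_h$ only on the elements in the support of $\varphi$. The coupling is therefore that of the mass matrix of $V_h$, whatever the coefficients are.
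\end{remark}

\begin{theorem}[Existence of solutions]\label{thm:exist}
For every $\kappa>0$ and $\phi\in C^\infty(\R^d)$, system \eqref{eq:scheme} has a solution $w_h\in W_h$.
\end{theorem}
\begin{proof}
Constants in this proof may depend on $h$, $\kappa$, and $\phi$. For $w\in W_h$, define $\psi^a(w)$ and $\psi^\partial(w)$ as in Algorithm~\ref{alg:step}, and set
\[
J(w)=\mean{\ln w}{\Omega}-\frac1\beta\mean{e^{\psi^a(w)}}{\Omega\times\cA}-\frac1\beta\mean{e^{\psi^\partial(w)}}{\partial\Omega}-\cS(w).
\]
This is a $C^1$ function on the nonempty open set $W_h$, and \eqref{eq:scheme} states that $J'(w_h)=0$. It suffices to show that $J$ attains its maximum.

Write $w=e^tw_0$ with $t\in\R$ and $\max_{\Omega_h}w_0=1$. Since $\Omega_h$ is connected, \eqref{eq:inverse} bounds $w_0$ from below by a positive constant and bounds $\ln w_0$ in $W^{2,\infty}(\Omega)$. We always have $J(w)\le t-\cS(w_0)$. For $t\ge0$, we also have $\psi^\partial(w)\ge\beta t-C$ in Problem~\ref{pb:bvp} and $\psi^a(w)\ge\beta\lambda t-C$ in Problem~\ref{pb:periodic}. Hence, $t$ and $\cS(w_0)$ remain bounded along a maximizing sequence.

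A subsequence therefore converges to a positive function $w\in\overline{W_h}$, and $\cS(w)<\infty$ by Fatou's lemma, with $\Theta(1/4)=\infty$. Suppose that $w(x_0)=\frac14\mean{w}{T}$ for some $x_0\in T$. Then $\Theta(w(x)/\mean{w}{T})\ge C^{-1}|x-x_0|^{-d-1}$ for $x\in T$ near $x_0$, which is not integrable. Thus $w\in W_h$, and $w$ is a maximizer.
\end{proof}

We do not claim uniqueness. All estimates below hold for \emph{every} solution of \eqref{eq:scheme}, so it is not necessary to find a global maximizer of $J$.

\subsection{Stability}
Define the set of discrete subsolutions
\[
\cK_h=\{w\in V_h:\ w\ge\tfrac12\mean{w}{T}>0\text{ on each }T\in\Th,\ \ \cU(w)\text{ is a strong subsolution}\}\subset W_h .
\]
The following lemma is our substitute for a discrete comparison principle.

\begin{lemma}[Stability]\label{lem:stab}
Let $w_h$ solve \eqref{eq:scheme}. Then the mass balance
\begin{equation}\label{eq:mass}
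\mean{c^ae^{\psi_h^a}}{\Omega\times\cA}+\mean{e^{\psi_h^\partial}}{\partial\Omega}=1
\end{equation}
holds. Moreover, for any $w^*\in\cK_h$, the function $z=w^*/w_h=\exp((\cU(w^*)-u_h)/\kappa)$ satisfies
\begin{equation}\label{eq:stab}
\mean{z}{\Omega}\le4,\qquad\mean{ze^{\psi_h^a}}{\Omega\times\cA}\le2\beta .
\end{equation}
\end{lemma}
\begin{proof}
Testing \eqref{eq:scheme} with $\varphi=w_h$ gives \eqref{eq:mass}, because $L^a1=c^a$ and $\cS'(w_h)w_h=0$.

Next, we test with $\varphi=w^*$ and bound the three terms on the left. Since $\cU(w^*)$ is a strong subsolution,
\[
L^a(\ln z)=\frac{L^a\cU(w^*)-L^au_h}{\kappa}\le\frac{f^a-L^au_h}{\kappa}=-\frac{\psi_h^a}{\beta}.
\]
Inequality \eqref{eq:chain} and the elementary bound $se^s\ge e^s-1$ then yield
\[
e^{\psi_h^a}L^az\le c^ae^{\psi_h^a}-\frac z\beta\,\psi_h^ae^{\psi_h^a}\le c^ae^{\psi_h^a}+\frac z\beta-\frac z\beta\,e^{\psi_h^a}.
\]
On $\partial\Omega$, we have $\ln z\le-\psi_h^\partial/\beta$, and so
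\[
e^{\psi_h^\partial}z\le e^{(1-1/\beta)\psi_h^\partial}\le1+e^{\psi_h^\partial}.
\]
Finally, the integrand in \eqref{eq:Sprime} vanishes unless $w_h<\frac12\mean{w_h}{T}$. At such points, $\Theta'\le0$ and $w^*\mean{w_h}{T}-w_h\mean{w^*}{T}\ge0$. Hence, $\cS'(w_h)w^*\le0$.

Inserting these three bounds into \eqref{eq:scheme} and using \eqref{eq:mass}, we obtain
\[
\Big(1-\frac1\beta\Big)\mean{z}{\Omega}+\frac1\beta\mean{ze^{\psi_h^a}}{\Omega\times\cA}\le2 .
\]
Since $\beta\ge2$, this proves \eqref{eq:stab}.
\end{proof}

\section{Error estimates in the maximum norm}\label{sec:error}
We first bound the error by the distance from $u$ to the discrete subsolutions. We then construct accurate discrete subsolutions. In this section, the parameters satisfy
\begin{equation}\label{eq:params}
h^{p-1}\le\kappa\le1,\qquad\|D^j\phi\|_\infty\le h^{-j},\quad j=1,2,3.
\end{equation}

\subsection{Reduction to discrete subsolutions}
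\begin{prop}\label{prop:cea}
There is a constant $C_1$ with the following property. If $h$ is small and \eqref{eq:params} holds, then every output $u_h$ of Algorithm~\ref{alg:step} satisfies
\[
\|u-u_h\|_\infty\le\|u-\cU(w^*)\|_\infty+C_1\kappa\Lambda\qquad\forall w^*\in\cK_h .
\]
\end{prop}
\begin{proof}
Set $M=\|u-u_h\|_\infty$, $\delta=\|u-\cU(w^*)\|_\infty$, and $z=w^*/w_h$.

\textit{Step 1} (Lower bound for $u_h$). By \eqref{eq:inverse} and the Lipschitz regularity of $\Omega$, the function $\ln z$ is Lipschitz on $\overline\Omega$ with constant $C/h$. For any $x\in\overline\Omega$, the points of $\Omega$ within distance $h$ of $x$ form a set of measure at least $h^d/C$, and $z\ge z(x)/C$ on that set. The first bound in \eqref{eq:stab} thus gives $z(x)\lesssim h^{-d}$. Taking logarithms, we find
\begin{equation}\label{eq:lower}
u-u_h\le\delta+\kappa\ln z\le\delta+C\kappa\Lambda\quad\text{in }\overline\Omega .
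\end{equation}

\textit{Step 2} (Pointwise bound for the residual). By \eqref{eq:inverse} and \eqref{eq:params},
\begin{equation}\label{eq:uh}
\|u_h\|_\infty\le C+M,\qquad\|D^ju_h\|_{L^\infty(T\cap\Omega)}\lesssim h^{-j},\quad j=1,2,3,\quad T\in\Th .
\end{equation}
Since $z\ge\exp(-(M+\delta)/\kappa)$ in $\Omega$, the second bound in \eqref{eq:stab} implies
\begin{equation}\label{eq:expint}
\mean{\exp(\beta R^a/\kappa)}{\Omega\times\cA}\le2\beta\exp\big((M+\delta)/\kappa\big),\qquad R^a:=L^au_h-f^a .
\end{equation}
Let $\theta=h^{(p+3)/\gamma}$. Fix $a_0\in\cA$ and a point $x_0\in\Omega$ that is interior to an element $T$ and satisfies $\dist(x_0,\partial\Omega)>\theta$. By shape regularity and Condition~\ref{cond:measure}, the set
\[
G=\{x\in T:|x-x_0|\le\theta\}\times\{a:|Q^a(x_0)-Q^{a_0}(x_0)|\le\theta\}\subset\Omega\times\cA
\]
has measure at least $\theta^{d+n}/C$. For $(x,a)\in G$, we have $|Q^a(x)-Q^{a_0}(x_0)|\lesssim\theta^\gamma$. Together with \eqref{eq:uh}, this gives
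\[
|R^a(x)-R^{a_0}(x_0)|\le\omega:=C\theta^\gamma(h^{-3}+M).
\]
We restrict the integral in \eqref{eq:expint} to $G$ and take logarithms. Since $\ln(1/\theta)\lesssim\Lambda$, we arrive at
\begin{equation}\label{eq:residual}
R^{a_0}(x_0)\le\rho:=\frac{M+\delta}{\beta}+\omega+C\kappa\Lambda .
\end{equation}

\textit{Step 3} (Boundary values). A surface ball of radius $\theta$ in $\partial\Omega$ has measure at least $\theta^{d-1}/C$. On such a ball, $u_h-g$ varies by at most $C\theta^\gamma h^{-1}$. By \eqref{eq:mass}, the mean of $\exp(\beta(u_h-g)/\kappa)$ over $\partial\Omega$ is at most one. Restricting to the ball and taking logarithms, we obtain $u_h-g\le\rho$ on $\partial\Omega$, after enlarging the constants in $\omega$ and $\rho$.

\textit{Step 4} (Upper bound for $u_h$). Since $V_h\subset C^1$, we have $u_h\in W^{2,\infty}(\Omega)$. Steps 2 and 3 allow us to apply Lemma~\ref{lem:comp}. Using \eqref{eq:uh}, $\|B\|_\infty\le\beta/4$, and $\theta^\gamma=h^{p+3}$, we get
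\[
u_h-u\le\frac{M+\delta}{4}+C\kappa\Lambda+Ch^p+Ch^{p+3}M\le\frac M2+\frac\delta4+C\kappa\Lambda
\]
for small $h$, because $h^p\le\kappa$. If $M=\max(u_h-u)$, this yields $M\le\delta/2+C\kappa\Lambda$. Otherwise, $M=\max(u-u_h)$ and \eqref{eq:lower} applies.
\end{proof}

\subsection{Construction of discrete subsolutions}
\begin{lemma}\label{lem:approx}
For every $K\ge1$, there are constants $C_2(K)$ and $h_0(K)>0$ such that the following holds for $h\le h_0(K)$. If $v\in\cK$ satisfies
\begin{equation}\label{eq:resolved}
\|D^j(v-\phi)\|_{L^\infty(\Omega^*)}\le K\kappa\epsilon^{-j},\qquad1\le j\le p+1,
\end{equation}
then there exists $w^*\in\cK_h$ with $\|v-\cU(w^*)\|_\infty\le C_2(K)\kappa$.
\end{lemma}
\begin{proof}
For a number $N>0$ to be chosen, define
\[
\zeta=\frac{v-\phi}{\kappa}-NB,\qquad w^*=I_he^\zeta,\qquad r=e^{-\zeta}w^*-1 .
\]
Below, $C_K$ denotes constants that depend on $K$ but not on $N$, and $h$ is small depending on both.

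Since $\epsilon\to0$, we have $|D^j\zeta|\le(K+1)\epsilon^{-j}$ on $\Omega^*$ for $1\le j\le p+1$. By the chain rule,
\begin{equation}\label{eq:expder}
|D^je^{\pm\zeta}|\le C_K\epsilon^{-j}e^{\pm\zeta}\quad\text{on }\Omega^*,\qquad0\le j\le p+1 .
\end{equation}
The oscillation of $\zeta$ on each $T^*$ is at most $C_Kh/\epsilon$, which tends to zero. Condition~\ref{cond:space} and \eqref{eq:eps} therefore give, pointwise on each $T$,
\[
|D^j(w^*-e^\zeta)|\le C_Kh^{p+1-j}\epsilon^{-p-1}e^\zeta=C_Kh^{2-j}e^\zeta,\qquad j=0,1,2.
\]
The product rule, \eqref{eq:expder}, and $\epsilon\ge h$ now show that $|D^jr|\le C_Kh^{2-j}$ for $j=0,1,2$.

It follows that $w^*=e^\zeta(1+r)$ is positive and that $\max_Tw^*\le2\min_Tw^*$ for small $h$. In particular, $w^*\ge\frac12\mean{w^*}{T}$ on $T$. It also follows that
\[
|\ln(1+r)|+|L^a\ln(1+r)|\le C_K\quad\text{a.e.\ in }\Omega,\qquad\forall a\in\cA .
\]
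We choose $N$ to be the constant in this last bound. Since
\[
\cU(w^*)=v-N\kappa B+\kappa\ln(1+r),
\]
property \eqref{eq:barrier} shows that $\cU(w^*)$ is a strong subsolution. The claim holds with $C_2(K)=N(1+\|B\|_\infty)$.
\end{proof}

Combining Proposition~\ref{prop:cea} with Lemma~\ref{lem:approx}, we see that \eqref{eq:params} and \eqref{eq:resolved} imply
\begin{equation}\label{eq:onestep}
\|u-u_h\|_\infty\le\|u-v\|_\infty+(C_1+1)\kappa\Lambda
\end{equation}
as soon as $h$ is small depending on $K$, so that in particular $\Lambda\ge C_2(K)$. The constant $C_1$ does not depend on $K$. This will matter in Section~\ref{sec:iter}.

\subsection{A priori error estimates}
\begin{theorem}[Convergence to the viscosity solution]\label{thm:holder}
Let $u\in C^{0,\gamma}(\overline\Omega)$ solve Problem~\ref{pb:periodic} or Problem~\ref{pb:bvp}, and let Conditions~\ref{cond:measure} and~\ref{cond:space} hold. Take $\phi=0$ and $\kappa=h^{\gamma(p-1)/(p+1)}$. Then, for small $h$, every output of Algorithm~\ref{alg:step} satisfies
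\[
\|u-u_h\|_{L^\infty(\Omega)}\lesssim h^{\gamma\frac{p-1}{p+1}}\ln(1/h).
\]
\end{theorem}
\begin{proof}
Here $\kappa=\epsilon^\gamma$, and \eqref{eq:params} holds. The function $v=v_\epsilon$ of Lemma~\ref{lem:smooth} satisfies $\|u-v\|_\infty\lesssim\kappa$. It also satisfies \eqref{eq:resolved} with $K$ independent of $h$. The result follows from \eqref{eq:onestep}.
\end{proof}

\begin{remark}[The exponent]
For Lipschitz solutions and $p=2,3,4,5,7$, the orders are $\frac13,\frac12,\frac35,\frac23,\frac34$. The limiting order $\gamma$ is the worst-case order of best approximation of $C^{0,\gamma}$ functions by piecewise polynomials. Every such function occurs as a solution: take $\sigma^a=0$, $b^a=0$, and $c^a=1$. We do not know whether the exponent is sharp for fixed $p$.
\end{remark}

\subsection{A convex variant}
One may also impose the subsolution inequalities exactly. This gives a convex program with pointwise constraints in place of a system of equations.

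\begin{prop}[Uniqueness and guaranteed lower bounds]\label{prop:convex}
Let $h$ be small and $\cK_h\ne\emptyset$. Then $\cK_h$ is convex, and $\mean{\ln w}{\Omega}$ has a unique maximizer $\widehat w_h$ over $\cK_h$. Moreover,
\[
0\le u-\cU(\widehat w_h)\le\inf_{w^*\in\cK_h}\|u-\cU(w^*)\|_\infty+C\kappa\Lambda\quad\text{in }\overline\Omega .
\]
In particular, $\cU(\widehat w_h)$ satisfies the estimate of Theorem~\ref{thm:holder} for the parameters chosen there.
\end{prop}
\begin{proof}
The boundary constraint reads $w\le\exp((g-\phi)/\kappa)$, which is affine in $w$. After multiplication by $w$, the interior constraint reads
\[
(L^a\phi-f^a)w+\kappa\Big(-A^a:D^2w+b^a\cdot\nabla w+\frac{|(\sigma^a)^\top\nabla w|^2}{w}+c^aw\ln w\Big)\le0 .
\]
The left side is convex in $w$, so $\cK_h$ is convex. Lemma~\ref{lem:comp} gives $\cU(w)\le u$ for $w\in\cK_h$. Together with \eqref{eq:inverse} and the connectedness of $\Omega_h$, this shows that the superlevel sets of the objective in $\cK_h$ are compact. The objective is strictly concave because the interior of every element meets $\Omega$. Hence, there is a unique maximizer.

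The optimality condition in the direction $w^*-\widehat w_h$ is $\mean{w^*/\widehat w_h}{\Omega}\le1$. The upper bound now follows as in Step~1 of the proof of Proposition~\ref{prop:cea}. The last claim follows from Lemmas~\ref{lem:smooth} and~\ref{lem:approx}.
\end{proof}

The optimality condition used here is the one that characterizes log-optimal portfolios \cite{BellCover}.

\section{High-order accuracy by iteration}\label{sec:iter}
Estimate \eqref{eq:onestep} improves as $\kappa$ decreases, while \eqref{eq:resolved} permits a small $\kappa$ only if $\phi$ is already accurate. We therefore double the proximal step size repeatedly and build each reference function from the previous iterate.

\subsection{The reference function}
Let $\ell=\epsilon\Lambda$. Choose smooth functions $\chi_i$ that sum to one on a neighborhood of $\Omega^*$ and satisfy $|\chi_i|_j\lesssim\ell^{-j}$ for $0\le j\le p+1$. Their supports are required to meet $\Omega^*$, to have diameter $O(\ell)$, and to have bounded overlap. Since $\Omega$ is Lipschitz, there are balls $D_i\subset\Omega$ of radius comparable to $\ell$ within distance $O(\ell)$ of $\operatorname{supp}\chi_i$. Let $P_i$ be the $L^2(D_i)$-projection onto polynomials of degree at most $p$, and define
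\[
\cF y=\sum_i\chi_iP_iy\in C^\infty(\R^d),\qquad y\in L^\infty(\Omega).
\]
This is a standard quasi-interpolant on the coarser scale $\ell$. It is applied explicitly between solves and does not change the coupling in \eqref{eq:scheme}.

\begin{lemma}\label{lem:filter}
There is a constant $C_3\ge1$ such that, for all $y\in L^\infty(\Omega)$, $v\in C^\infty(\R^d)$, and $0\le j\le p+1$,
\[
\|D^j(v-\cF y)\|_{L^\infty(\Omega^*)}\le C_3\ell^{-j}\big(\|v-y\|_\infty+\ell^{p+1}|v|_{p+1}\big).
\]
\end{lemma}
\begin{proof}
Fix $x\in\Omega^*$, and let $\pi$ be the Taylor polynomial of degree $p$ of $v$ at $x$. Near $x$,
\[
v-\cF y=(v-\pi)-\sum_i\chi_iP_i(y-\pi).
\]
If $x\in\operatorname{supp}\chi_i$, then $|y-\pi|\le\|v-y\|_\infty+C\ell^{p+1}|v|_{p+1}$ on $D_i$. The product rule, scaling, and the equivalence of norms on polynomials give the claim.
\end{proof}

\subsection{The iteration and its error}
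The iteration is given in Algorithm~\ref{alg:iter}. Its stopping test is a form of Lepski\u{\i}'s balancing principle \cite{Lepskii}. At most $(p-1)\log_2(1/h)$ systems are solved.

\begin{algorithm}[htb]
\caption{The Iterated Logarithmic Proximal Galerkin Method}\label{alg:iter}
\begin{algorithmic}[1]
\State Set $u_h^0=0$ and $\kappa_k=2^{-k}$ for $k\ge0$.
\For{$k=1,2,\dots$ with $\kappa_k\ge h^{p-1}$}
\State Let $u_h^k$ be any output of Algorithm~\ref{alg:step} with $\kappa=\kappa_k$ and $\phi=\cF u_h^{k-1}$.
\State If $\|u_h^k-u_h^{k-1}\|_\infty>\kappa_k\Lambda^2$, stop and return $u_h=u_h^{k-1}$.
\EndFor
\State Return the last iterate as $u_h$.
\end{algorithmic}
\end{algorithm}

The error is measured against the best approximation of $u$ by smooth subsolutions,
\[
E_h=\ell^{p+1}+\inf_{v\in\cK}\big(\|u-v\|_\infty+\ell^{p+1}|v|_{p+1}\big),\qquad\text{where }\ \ell^{p+1}=h^{p-1}\Lambda^{p+1}.
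\]
Taking $t=\ell$ in Lemma~\ref{lem:smooth} shows that
\begin{equation}\label{eq:Eh}
E_h\lesssim\ell^\gamma .
\end{equation}

\begin{theorem}[Best approximation in the maximum norm]\label{thm:iter}
Let $u$ solve Problem~\ref{pb:periodic} or Problem~\ref{pb:bvp}, and let Conditions~\ref{cond:measure} and~\ref{cond:space} hold. Set $C_*=C_1+2$. For small $h$, Algorithm~\ref{alg:iter} accepts every iterate with $2^{-k}\Lambda\ge E_h$, and these iterates satisfy
\begin{equation}\label{eq:contract}
\|u-u_h^k\|_\infty\le C_*2^{-k}\Lambda .
\end{equation}
The returned function satisfies
\begin{equation}\label{eq:best}
\|u-u_h\|_\infty\le4\Lambda E_h .
\end{equation}
\end{theorem}
\begin{proof}
Let $k_*$ be the largest integer with $\kappa_{k_*}\Lambda\ge E_h$. By \eqref{eq:Eh}, $k_*\ge0$ for small $h$. Moreover,
\[
h^{p-1}\le\kappa_{k_*},\qquad\kappa_{k_*}\Lambda<2E_h .
\]
By the definition of $E_h$, we may fix $v\in\cK$ with $\|u-v\|_\infty+\ell^{p+1}|v|_{p+1}\le E_h$.

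\textit{Step 1} (Induction). For $k=0$, estimate \eqref{eq:contract} holds once $\Lambda\ge\|u\|_\infty$. Let $1\le k\le k_*$ and assume \eqref{eq:contract} for $k-1$. Put $\phi=\cF u_h^{k-1}$ and $K=C_3(1+2C_*)$. For $1\le j\le p+1$, Lemma~\ref{lem:filter} and the bound $\Lambda\ell^{-j}\le\epsilon^{-j}$ give
\[
\|D^j(v-\phi)\|_{L^\infty(\Omega^*)}\le C_3\ell^{-j}\big(E_h+2C_*\kappa_k\Lambda\big)\le K\kappa_k\Lambda\ell^{-j}\le K\kappa_k\epsilon^{-j}.
\]
This is \eqref{eq:resolved}. Applying the same lemma with the zero function in place of $v$, we find
\[
\|D^j\phi\|_\infty\le C_3\ell^{-j}\big(\|u\|_\infty+C_*\Lambda\big)\lesssim\epsilon^{-j},\qquad j=1,2,3 .
\]
Since $h/\epsilon\to0$, this gives \eqref{eq:params} for small $h$. The constant $K$ depends on neither $k$ nor $h$, so \eqref{eq:onestep} applies below a single threshold for $h$. It yields
\[
\|u-u_h^k\|_\infty\le E_h+(C_1+1)\kappa_k\Lambda\le C_*\kappa_k\Lambda ,
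\]
which is \eqref{eq:contract}. In addition, $\|u_h^k-u_h^{k-1}\|_\infty\le3C_*\kappa_k\Lambda\le\kappa_k\Lambda^2$ once $\Lambda\ge3C_*$. Hence, $u_h^k$ is accepted.

\textit{Step 2} (The returned iterate). By Step 1, $u_h=u_h^m$ for some $m\ge k_*$. Every iterate up to $u_h^m$ has passed the test. Therefore,
\[
\|u-u_h\|_\infty\le C_*\kappa_{k_*}\Lambda+\sum_{k>k_*}\kappa_k\Lambda^2=(C_*+\Lambda)\kappa_{k_*}\Lambda\le4\Lambda E_h .\qedhere
\]
\end{proof}

\begin{corollary}[Convergence rates]\label{cor:rates}
For small $h$, the output of Algorithm~\ref{alg:iter} satisfies
\[
\|u-u_h\|_\infty\lesssim h^{\gamma\frac{p-1}{p+1}}\Lambda^{1+\gamma}.
\]
If, in addition, $u$ extends to a function in the H\"older space $C^s(\R^d)$ with $2<s\le p+1$, then
\[
\|u-u_h\|_\infty\le C_s\,h^{s-2}\Lambda^{p+2},
\]
where $C_s$ also depends on $s$ and on the $C^s$ norm of the extension.
\end{corollary}
\begin{proof}
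The first bound follows from \eqref{eq:Eh} and \eqref{eq:best}. For the second, note that $u$ is itself a strong subsolution. Let $\widetilde u$ be the convolution of $u$ with a smooth, compactly supported kernel of width $h$ that reproduces polynomials of degree $p$. By Taylor's theorem,
\[
\|u-\widetilde u\|_{W^{2,\infty}(\Omega)}\le C_sh^{s-2},\qquad|\widetilde u|_{p+1}\le C_sh^{s-p-1}.
\]
By \eqref{eq:barrier}, the function $v=\widetilde u-C_s'h^{s-2}B$ belongs to $\cK$ for a suitable constant $C_s'$. Hence, $E_h\le C_s''h^{s-2}\Lambda^{p+1}$, and \eqref{eq:best} completes the proof.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lem:comp} and~\ref{lem:smooth}}\label{sec:appendix}
Both proofs use a mollifier that samples only interior values. For a bounded Lipschitz domain, there is a vector field $\nu\in C_c^\infty(\R^d;\R^d)$ such that
\[
\dist(x+t\nu(x),\R^d\setminus\Omega)>2t\qquad\text{for all }x\in\overline\Omega\text{ and all small }t>0;
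\]
see \cite[Section~2]{EG}. On the torus, we take $\nu=0$. Let $\eta_t\ge0$ be a standard mollifier supported in the ball of radius $t$, and define
\[
\cM_ty(x)=(\eta_t*y)(x+t\nu(x)).
\]
Fix $x\in\overline\Omega$ and $a\in\cA$. By the chain rule,
\begin{equation}\label{eq:frozen}
L^a\cM_ty(x)=(\eta_t*\widetilde Ly)(x+t\nu(x)),\qquad
\widetilde Ly=-\widetilde\sigma\widetilde\sigma^\top:D^2y+\widetilde b\cdot\nabla y+c^a(x)y,
\end{equation}
where $\widetilde L$ acts in the sense of distributions and has the constant coefficients
\[
\widetilde\sigma=(I+tD\nu(x))\sigma^a(x),\qquad
\widetilde b=(I+tD\nu(x))b^a(x)-t\big(A^a(x):D^2\nu_i(x)\big)_{i=1}^d .
\]
Every point $x'$ within distance $2t$ of $x+t\nu(x)$ lies in $\Omega$ and satisfies
\begin{equation}\label{eq:close}
|\widetilde\sigma-\sigma^a(x')|+|\widetilde b-b^a(x')|+|c^a(x)-c^a(x')|\lesssim t,\qquad|f^a(x)-f^a(x')|\lesssim t^\gamma .
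\end{equation}
Matrices are measured in the Frobenius norm.

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Let $\widetilde y=\cM_\theta y$, which is smooth on a neighborhood of $\overline\Omega$. It samples $y$ only at distance greater than $\theta$ from $\partial\Omega$. By \eqref{eq:frozen} and \eqref{eq:close}, there is a number $\rho_1=C\theta^\gamma(1+\|y\|_{W^{2,\infty}(\Omega)})$ such that
\[
F[\widetilde y]\le\rho+\rho_1\quad\text{and}\quad|\widetilde y-y|\le\rho_1\quad\text{in }\overline\Omega .
\]
By \eqref{eq:barrier}, the function $y_1=\widetilde y-(\rho+2\rho_1)B$ satisfies $F[y_1]<0$ in $\overline\Omega$ and $y_1\le g$ on $\partial\Omega$.

Suppose that $y_1-u$ has a positive maximum $s$ over $\overline\Omega$, attained at $x_0$. Then $y_1-s$ touches $u$ from below at $x_0$. If $x_0\in\partial\Omega$, then $u(x_0)<y_1(x_0)\le g(x_0)$. In all cases, the supersolution property gives $F[y_1-s](x_0)\ge0$. However, $c^a\ge0$ implies $F[y_1-s]\le F[y_1]<0$, a contradiction.

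Thus $y_1\le u$, and so $y-u\le(\rho+3\rho_1)\|B\|_\infty$. For a strong subsolution, we take $\rho=0$ and let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
We mollify a sup-convolution, in the spirit of \cite{Ishii}.

\textit{Step 1} (Sup-convolution). Extend $u$ to a bounded function on $\R^d$ with $\gamma$-H\"older constant at most $H$, where $H\ge1$. Set $P=2Ht^{\gamma-2}$ and
\[
U(x')=\max_{x''\in\R^d}\Big(u(x'')-\frac P2|x'-x''|^2\Big).
\]
Any maximizer satisfies $\frac P2|x'-x''|^2\le H|x'-x''|^\gamma$, and hence $|x'-x''|\le t$. It follows that $0\le U-u\le Ht^\gamma$ and $|\nabla U|\le Pt=2Ht^{\gamma-1}$ a.e. The function $U+\frac P2|\cdot|^2$ is convex. By Alexandrov's theorem, $U$ is twice differentiable almost everywhere. Its distributional Hessian is the sum of this pointwise Hessian and a positive semidefinite singular measure.

\textit{Step 2} (A pointwise inequality). Fix $x\in\overline\Omega$ and $a\in\cA$, and let $\widetilde L$ be as in \eqref{eq:frozen}. Let $x'$ be a point of twice differentiability of $U$ within distance $t$ of $x+t\nu(x)$, and let $x''$ be a corresponding maximizer. Then $x''\in\Omega$, the bounds \eqref{eq:close} hold at $x''$, and $q:=\nabla U(x')=P(x''-x')$.

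For $\tau>0$, put $X=D^2U(x')+\tau I$. The matrix $X+PI$ is positive definite. We may therefore define a symmetric matrix $Y$ by
\begin{equation}\label{eq:Y}
Y\xi\cdot\xi=\min_{\xi'\in\R^d}\big(X\xi'\cdot\xi'+P|\xi-\xi'|^2\big),
\end{equation}
where the minimum is attained at $\xi'=P(X+PI)^{-1}\xi$. With this $\xi'$ and for small $\xi$, the definition of $U$ gives
\[
u(x''+\xi)\le U(x'+\xi')+\frac P2|x''-x'+\xi-\xi'|^2\le u(x'')+q\cdot\xi+\frac12Y\xi\cdot\xi .
\]
Since $u$ is a viscosity subsolution, we conclude that
\[
-A^a(x''):Y+b^a(x'')\cdot q+c^a(x'')u(x'')\le f^a(x'').
\]
We now use \eqref{eq:Y} with $\xi$ a column of $\sigma^a(x'')$ and with the corresponding column of $\widetilde\sigma$ as a competitor. Summing over the columns, we obtain
\[
A^a(x''):Y\le\widetilde\sigma\widetilde\sigma^\top:X+P|\sigma^a(x'')-\widetilde\sigma|^2\le\widetilde\sigma\widetilde\sigma^\top:X+Ct^\gamma .
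\]
We also have $|q|\lesssim t^{\gamma-1}$ and $|U(x')-u(x'')|\le Ht^\gamma$. Using \eqref{eq:close} for the lower-order terms and letting $\tau\to0$, we find
\[
-\widetilde\sigma\widetilde\sigma^\top:D^2U(x')+\widetilde b\cdot\nabla U(x')+c^a(x)U(x')\le f^a(x)+Ct^\gamma .
\]

\textit{Step 3} (Mollification). The singular part of $D^2U$ contributes a nonpositive measure to $\widetilde LU$. Hence, Step 2 and \eqref{eq:frozen} give $L^a\cM_tU\le f^a+Ct^\gamma$ in $\overline\Omega$ for all $a\in\cA$. Step 1 gives $|\cM_tU-u|\lesssim t^\gamma$ and $|\cM_tU|_j\le C_jt^{\gamma-j}$ for $j\ge1$. Since $u\le g$ on $\partial\Omega$, property \eqref{eq:barrier} shows that $v_t=\cM_tU-Ct^\gamma B$ belongs to $\cK$ for a sufficiently large constant $C$. This function satisfies the stated bounds.
\end{proof}

\end{document}
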